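\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}\newcommand{\cO}{\mathcal O}
\newcommand{\p}{\mathfrak p}\newcommand{\m}{\mathfrak m}\newcommand{\n}{\mathfrak n}
\newcommand{\cS}{\mathcal S}\newcommand{\one}{\mathbf 1}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\operatorname{Aut}}\newcommand{\St}{\operatorname{St}}
\newcommand{\disc}{\operatorname{disc}}\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\gen}{\mathrm{gen}}\newcommand{\nm}{\mathrm{nm}}
\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}
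\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}

\begin{document}
\title{Secondary terms in the counting functions of\\ quartic extensions of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be any number field. We show that the smoothed count of primitive quartic extensions of $k$, subject to any finite set of local conditions, has explicit terms of orders $X$ and $X^{5/6}$, with error $O(X^{4/5+\epsilon})$. We do this in each Steinitz class separately. The main term is the same for all classes, while the secondary term depends on the class through the cubic characters of the class group.
\end{abstract}

\section{Introduction}

Bhargava \cite{Bh2} proved that the number of $S_4$-quartic fields of discriminant at most $X$ grows linearly in $X$. Shankar and Tsimerman \cite{ST1,ST2} found the next term, of order $X^{5/6}$, in the smoothed count, with error $O(X^{13/16+\epsilon})$. Over a general number field $k$ the main term is due to Bhargava--Shankar--Wang \cite{BSW}, and to our knowledge no secondary term has been obtained for any $k\neq\Q$. Here we obtain it for every $k$. The proof does not assume the results of \cite{ST1,ST2}.

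We need some notation. Let $d_k$ be the absolute value of the discriminant of $k$, and let $r_k$ be the residue of $\zeta_k$ at $1$. The norm of a prime $\p$ is always written $q$. Haar measure on $k_v$ gives $\cO_\p$ volume $1$, is Lebesgue measure on $\R$, and is twice Lebesgue measure on $\C$.

A quartic field extension $K/k$ is \emph{primitive} if it has no proper intermediate field, that is, if its Galois group is $S_4$ or $A_4$. Let $\Delta(K)$ be its relative discriminant and $\St(K)\in\Cl(k)$ the Steinitz class of $\cO_K$. For each place $v$ let $\Sigma_v$ be a set of \'etale quartic $k_v$-algebras, containing all of them for almost all $v$. Let $F(\Sigma)$ be the set of isomorphism classes of primitive $K$ with $K\otimes k_v\in\Sigma_v$ for all $v$. For $\psi\in C_c^\infty(\R_{>0})$ and a character $\omega$ of $\Cl(k)$, put
\[
N_\Sigma(\psi,\omega,X):=\sum_{K\in F(\Sigma)}\omega(\St(K))\,\psi\Bigl(\frac{N\Delta(K)}{X}\Bigr).
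\]

We also view $\omega$ as an idele class character. For a ternary quadratic form $A$ over $k_v$, let $\disc(A)$ be four times the determinant of its matrix. Put $\varepsilon^+(A)=1$, and put $\varepsilon^-(A)=1$ or $-1$ according as $A$ is isotropic or not. If $\omega^3=1$ and $x=(A,B)$ is a pair of such forms, set
\begin{equation}\label{eq:M}
M_v^\pm(x):=\int_{k_v}\varepsilon^\pm(A+tB)\,\omega_v^2(\disc(A+tB))\,|\disc(A+tB)|_v^{-2/3}\,dt .
\end{equation}
Pairs $x$ parametrize quartic algebras and rings (\S2.1). For a quartic $k_v$-algebra $K$ let $M_v^\pm(K)=M_v^\pm(x)$. Here $x$ represents the maximal order of $K$ if $v$ is finite, and represents $K$ with $|\Delta(x)|_v=1$ if $v$ is infinite. With $\mathcal B=\Gamma(1/3)^2/\Gamma(2/3)$, the values at infinite places are
\begin{equation}\label{eq:table}
\begin{array}{c|cccc}
K&\R^4&\R^2\times\C&\C^2\ (k_v=\R)&\C^4\ (k_v=\C)\\\hline
M^+&3\mathcal B&\sqrt3\,\mathcal B&3\mathcal B&2\pi\Gamma(1/3)^3/\Gamma(2/3)^3\\
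M^-&3\mathcal B&\sqrt3\,\mathcal B&\mathcal B&2\pi\Gamma(1/3)^3/\Gamma(2/3)^3
\end{array}
\end{equation}
Finally define the secondary masses
\[
m_v^\pm:=\sum_{K\in\Sigma_v}\frac{M_v^\pm(K)}{\#\Aut(K)}\quad(v\mid\infty),\qquad
m_\p^\pm:=\Bigl(1-\frac1q\Bigr)\sum_{K\in\Sigma_\p}\frac{|\Delta(K)|_\p\,M_\p^\pm(K)}{\#\Aut(K)}.
\]

\begin{Theorem}\label{thm:main}
For all $k$, $\Sigma$, $\psi$, $\omega$ and $\epsilon>0$,
\[
N_\Sigma(\psi,\omega,X)=C_1(\Sigma,\omega)\,\wt\psi(1)X+C_{5/6}(\Sigma,\omega)\,\wt\psi(5/6)X^{5/6}+O(X^{4/5+\epsilon}),
\]
where $\wt\psi$ is the Mellin transform of $\psi$. The constant $C_1(\Sigma,\omega)$ vanishes unless $\omega=1$, and
\[
C_1(\Sigma,1)=\frac{r_k}2\prod_{v\mid\infty}\Bigl(\sum_{K\in\Sigma_v}\frac1{\#\Aut(K)}\Bigr)\prod_\p\Bigl(\Bigl(1-\frac1q\Bigr)\sum_{K\in\Sigma_\p}\frac{|\Delta(K)|_\p}{\#\Aut(K)}\Bigr).
\]
The constant $C_{5/6}(\Sigma,\omega)$ vanishes unless $\omega^3=1$, in which case it equals
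\[
\frac{r_k}{6\sqrt{d_k}}\biggl(L(\tfrac13,\omega^2)\prod_{v\mid\infty}m_v^+\prod_\p\Bigl(1-\frac{\omega^2(\p)}{q^{1/3}}\Bigr)m_\p^+
+L(\tfrac23,\omega)\prod_{v\mid\infty}m_v^-\prod_\p\Bigl(1-\frac{\omega(\p)}{q^{2/3}}\Bigr)m_\p^-\biggr).
\]
Both products converge absolutely.
\end{Theorem}

To first order, Steinitz classes are equidistributed; see Kable--Wright \cite{KW} in degrees $2$ and $3$, and \cite{BSW}. For cubic algebras over $\cO_k$, Taniguchi \cite{Ta} observed that cubic class group characters enter the second term. The same happens for quartic fields.

\begin{Theorem}\label{thm:steinitz}
For $\mathfrak c\in\Cl(k)$, the smoothed count of the $K\in F(\Sigma)$ with $\St(K)=\mathfrak c$ is
\[
\frac1{\#\Cl(k)}\Bigl(C_1(\Sigma,1)\wt\psi(1)X+\sum_{\omega^3=1}\overline{\omega}(\mathfrak c)\,C_{5/6}(\Sigma,\omega)\,\wt\psi(5/6)X^{5/6}\Bigr)+O(X^{4/5+\epsilon}).
\]
If $\omega^3=1$ and $L(1/3,\omega^2)\neq0$, then $C_{5/6}(\Sigma,\omega)\ne0$ for some $\Sigma$.
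\end{Theorem}

The general theory of Sato--Shintani \cite{SS} allows the zeta functions of pairs of ternary quadratic forms, studied by Yukie \cite{Yu}, to have a double pole at $5/6$. Over $\Q$ this is ruled out in \cite{ST2}.

\begin{Theorem}\label{thm:shintani}
Over every number field, these Shintani zeta functions $($defined in \S2.2$)$ have at most a simple pole at $s=5/6$.
\end{Theorem}

\begin{Remark}
We do not remove the smoothing, and we obtain nothing for quintic fields. Nor do we separate the $A_4$-extensions for general $k$. They can be omitted when $\Sigma$ excludes them, and also when $k=\Q$, by \cite{BSTTTZ}. So for $k=\Q$, Theorem \ref{thm:main} lowers the exponent $13/16$ of \cite{ST2} to $4/5$.

For $k=\Q$ our constants agree with those of \cite{ST2} for the signatures $\R^4$ and $\C^2$, if the determinant there is that of the even Gram matrix and the Hasse invariant is $\varepsilon^-$. For $\R^2\times\C$ our constant is one third of the one printed there. The ratio $3:\sqrt3$ in \eqref{eq:table} is the one which, after division by the automorphism counts $6$ and $2$, gives the known ratio $1:\sqrt3$ of the secondary terms for real and complex cubic fields \cite{BST,TT}.
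\end{Remark}

\subsection*{Outline of the proof}

The overall plan is that of Shankar and Tsimerman: sieve with Shintani zeta functions, count the non-generic algebras separately, and find the secondary term in the cusp of $\GL_2$, as a value of the zeta function of ternary quadratic forms. We carry it out adelically, in four steps.

\begin{itemize}
\item[(1)] In \S3 we continue the Dirichlet series of all \'etale quartic algebras to $\Re(s)>4/5$. Sieving by a functional equation goes back to \cite{TT,BTT}, and we use the switching idea of \cite{BST}. No exact Fourier transform is needed, since non-maximality is a sum over one family of lattices plus a remainder that Plancherel's formula controls.
\item[(2)] In \S4 we do the same for the non-generic algebras, using binary cubic forms and Hecke $L$-functions.
\item[(3)] In \S5 we count generic orbits with finitely many local conditions imposed. The non-generic elements that we discard are shown to have a small field discriminant. The others are subtracted by unfolding, which shows directly that they give no term of order $X^{5/6}$. This replaces the indirect cancellation argument of \cite{ST2}.
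\item[(4)] In \S6 we impose maximality at more and more primes and pass to the limit.
\end{itemize}

\section{Background and preliminary results}

Implied constants may depend on $k$, $\Sigma$, $\psi$ and $\epsilon$.

\subsection{Orbits}

Let $V$ be the space of pairs $(A,B)$ of ternary quadratic forms, with coefficients $a_{ij},b_{ij}$. Let
\[
G=\{(g_2,g_3)\in\GL_2\times\GL_3:\det g_2\det g_3=1\},\qquad\chi(g)=\det g_3 .
\]
Every element of $\GL_2\times\GL_3$ acts on $V$ as a unique element of $G$. The \emph{resolvent} of $x=(A,B)$ is the binary cubic form $\disc(uA+vB)$, and $\Delta(x)$ is its discriminant. We have $\Delta(gx)=\chi(g)^2\Delta(x)$, and $g$ acts on $V$ with determinant $\chi(g)^2$.

Over a field of characteristic $0$, the orbits with $\Delta\neq0$ correspond to \'etale quartic algebras $K$, and the stabilizer is $\Aut(K)$ \cite{WY}. The algebra is that of the \emph{base scheme} $A=B=0$. We call $x$ \emph{generic} if $K$ is a primitive field. Equivalently, $x$ has irreducible resolvent and no rational base point.

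The $G(\cO_\p)$-orbits on $V(\cO_\p)$ correspond to quartic rings $R_x$ with a cubic resolvent ring, and $R_x$ has discriminant $\Delta(x)$ \cite{Bh1,Wo}. If the base scheme is finite modulo $\p$, then $R_x$ is its ring of functions and has a unique resolvent. A maximal order has a unique resolvent, and maximality of $R_x$ depends only on $x$ modulo $\p^2$. We write $x_K$ for a representative of the maximal order of $K$. The characteristic functions of $V(\cO_\p)$, of its maximal elements, and of its other elements are $\one$, $\one_{\max}$ and $\one_{\nm}$.

We also use binary cubic forms, with the twisted action of $G=\GL_2$ and $\chi=\det$. They parametrize cubic algebras and rings in the same way \cite{DW1}. The rest of this section applies to both spaces. The $b$-functions, defined up to a constant by $\Delta(\partial)\Delta^{s+1}=b(s)\Delta^s$, are \cite{Ki}
\[
(s+1)^2(s+\tfrac56)(s+\tfrac76)\quad\text{and}\quad\bigl((s+1)^2(s+\tfrac56)(s+\tfrac76)(s+\tfrac34)(s+\tfrac54)\bigr)^2
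\]
in the cubic and quartic cases respectively.

There are $O(X^{1+\epsilon})$ \'etale $k$-algebras of degree at most $4$ with $N\Delta\le X$. For cubic, $S_4$-quartic and imprimitive quartic fields see \cite{DW2,BSW,CDO}. For $A_4$-fields it follows from class field theory and the trivial bound on the class number of the cubic resolvent. Products of fields follow from these cases.

\subsection{Measures and zeta integrals}

Let $dg_v$ be the pullback of $|\Delta(x)|_v^{-1}dx$ under an orbit map, multiplied by $(1-1/q)^{-1}$ if $v$ is finite. Let $\gamma_\p$ be the volume of $G(\cO_\p)$. In the quartic case $\gamma_\p=(1-q^{-2})^2(1-q^{-3})$ for almost all $\p$. The measure $dg=r_k^{-1}d_k^{-\dim V/2}\prod_vdg_v$ is the Tamagawa measure. Its image under $|\chi|:G(\A)/G(k)\to\R_{>0}$ is $d^\times t$ \cite{We}.

For a $G(\cO_\p)$-invariant function $\phi$ on $V(k_\p)$ and an \'etale $k_\p$-algebra $K$, put
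\[
[\phi](K,s):=\sum_{g\in G(\cO_\p)\backslash G(k_\p)}\phi(gx_K)\,\omega(\chi(g))\,|\chi(g)|_\p^{2s}.
\]
The cosets with $gx_K$ integral correspond to orders of $K$ with a resolvent, the index being $|\chi(g)|_\p^{-1}$. In particular $[\one_{\max}]=1$. Let $\la\phi\ra_\sigma=\la\phi\ra_\sigma(K)$ be the same sum with $|\phi|$, $1$, $\sigma$ in place of $\phi$, $\omega$, $s$. If $|\Delta(K)|_\p=q^{-e}$, then
\begin{equation}\label{eq:vol}
\int_{G(k_\p)x_K}|\phi(x)|\,dx=\Bigl(1-\frac1q\Bigr)\frac{\gamma_\p\, q^{-e}}{\#\Aut(K)}\la\phi\ra_1 .
\end{equation}
Uniformly in $K$ we have
\begin{equation}\label{eq:one}
\la\one\ra_1=1+O(q^{-2}).
\end{equation}
For cubic algebras this follows from the formula $\la\one\ra_\sigma=\zeta_\p(4\sigma)\zeta_\p(6\sigma-1)\zeta_K(2\sigma)/\zeta_K(4\sigma)$ of \cite{DW1}. For quartic algebras it is proved in Lemma \ref{lem:orders}.

We identify $V$ with its dual, on which $G$ acts through $g\mapsto{}^tg^{-1}$. Let $\p\nmid6d_k$, and let $\phi$ be supported in $V(\cO_\p)$ and periodic modulo $\p^j$. Then $\wh\phi$ is supported in $\p^{-j}V(\cO_\p)$. By \eqref{eq:vol}, \eqref{eq:one}, Cauchy--Schwarz and Plancherel,
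\begin{equation}\label{eq:cauchy}
\la\wh\phi\ra_1\ll q^{(j\dim V+e)/2}\|\phi\|_2 .
\end{equation}

By linearity we may fix the algebra $K_\infty=K\otimes_\Q\R$. Let $f_\infty$ be $\psi(|\Delta(x)|_\infty)$ times a smooth function which is invariant under positive real scalars and, modulo them, compactly supported in the orbit of $K_\infty$. We scale it so that $\int f_\infty(gx)|\Delta(gx)|_\infty^s\,dg_\infty=\wt\psi(s)$ on that orbit. For $f=f_\infty\otimes\bigotimes_\p f_\p$, with each $f_\p$ a $G(\cO_\p)$-invariant Schwartz function and almost all equal to $\one$, define
\[
Z(f,s):=\int_{G(\A)/G(k)}\omega(\chi(g))|\chi(g)|^{2s}\sum_{x\in V(k),\ \Delta(x)\ne0}f(gx)\,dg .
\]
If $x\in V(k)$ represents $K$ and $g_\p x$ is maximal for every $\p$, then the idele $(\chi(g_\p))_\p$ represents $\St(K)$. Unfolding therefore gives, for $\Re(s)>1$,
\begin{equation}\label{eq:unfold}
Z(f,s)=c_k\,\wt\psi(s)\sum_K\frac{\omega(\St(K))}{\#\Aut(K)\,N\Delta(K)^s}\prod_\p[f_\p](K_\p,s),\qquad c_k:=r_k^{-1}d_k^{-\dim V/2}\prod_\p\gamma_\p .
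\end{equation}
The sum is over \'etale algebras with the given $K_\infty$. It is the \emph{Shintani zeta function} attached to $(f_\p)_\p$, $K_\infty$ and $\omega$.

\subsection{A sieve by convexity}

Let $S$ be a finite set of primes containing those dividing $6d_k$, and fix $f_\p$ for $\p\in S$. Put $\delta_\p(K)=q$ if $K$ is ramified at $\p$, and $\delta_\p(K)=1$ otherwise.

\begin{proposition}\label{prop:sieve}
For $\p\notin S$ and $i$ in a fixed finite set, let $\phi_{\p,i}$ be a $G(\cO_\p)$-invariant function on $V(\cO_\p)$, periodic modulo $\p^2$, with
\[
\la\phi_{\p,i}\ra_1(K)\ll q^{-\alpha_i}\delta_\p(K),\qquad\la\wh\phi_{\p,i}\ra_1(K)\ll q^{\beta_i}\delta_\p(K).
\]
For a tuple $\m=(\m_i)$ of pairwise coprime squarefree ideals prime to $S$, let $f_\m$ have component $\phi_{\p,i}$ at $\p\mid\m_i$ and $\one$ at the other primes outside $S$. Suppose that $0<\sigma_1<1$, and that $\alpha_i\sigma-\beta_i(1-\sigma)>1$ for all $i$ and all $\sigma\in[\sigma_1,1]$. Then each $b(s-2)Z(f_\m,s)$ is entire, and $\sum_\m|b(s-2)Z(f_\m,s)|$ converges uniformly and is bounded on $\sigma_1\le\Re(s)\le2$.
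\end{proposition}

\begin{proof}
Following \cite{SS}, define $f'_\m$ by replacing $f_\infty$ with $\Delta(\partial)(\Delta\cdot f_\infty)$, both factors being taken at one infinite place. Integration by parts gives $Z(f'_\m,s)=b(s-2)Z(f_\m,s)$. Both $f'_\m$ and its Fourier transform vanish wherever $\Delta$ vanishes at that place. Split the integral at $|\chi(g)|=1$ and apply Poisson summation. This shows that $Z(f'_\m,s)$ is entire, is bounded in vertical strips, and equals the zeta integral of $\wh{f'_\m}$ at $1-s$ with character $\omega^{-1}$.

For each $K$, the sum of $\prod_{\p\mid\n}\delta_\p(K)$ over squarefree $\n$ with $N\n\le M$ is $O(M\,N\Delta(K)^{\epsilon/2})$. Sum \eqref{eq:unfold} in absolute value over the $\m$ with $M_i\le N\m_i<2M_i$, and use \eqref{eq:one}. We find that $\sum_\m|Z(f'_\m,s)|$ is
\[
\ll\prod_iM_i^{1-\alpha_i+O(\epsilon)}\ \text{ on }\Re(s)=1+\epsilon,\qquad\ll\prod_iM_i^{1+\beta_i+O(\epsilon)}\ \text{ on }\Re(s)=-\epsilon .
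\]
The first bound also holds for $1+\epsilon\le\Re(s)\le2$. Apply the three lines theorem to $\sum_\m z_\m Z(f'_\m,s)$, for arbitrary $z_\m$ of modulus $1$. On $\Re(s)\ge\sigma_1$ this bounds the sum of absolute values by a fixed negative power of $\prod_iM_i$. Now sum over dyadic $M_i$.
\end{proof}

\section{Counting \'etale quartic algebras}

\subsection{Local estimates}

Fix a prime $\p$ of large norm, with uniformizer $\pi$. Consider the following sublattices of $V(\cO_\p)$:
\[
\begin{array}{ll}
L_1=\{a_{11}\in\p^2;\ a_{12},a_{13},b_{11}\in\p\},&L_1'=\{b_{22},b_{23},b_{33}\in\p\},\\
L_2=\{a_{ij},b_{ij}\in\p\text{ for }i,j\le2\},&L_2'=\{a_{33},b_{33}\in\p\},\\
L_3=\{A\equiv0\bmod\p\},&L_3'=V(\cO_\p).
\end{array}
\]
The maps sending $(A,B)$ to
\[
(A,\pi B)(x_1/\pi,x_2,x_3),\qquad\pi^{-1}(A,B)(x_1,x_2,\pi x_3),\qquad(A/\pi,B)
\]
carry $L_i$ onto $L_i'$ and divide $\Delta$ by $\pi^2$, $\pi^4$, $\pi^6$ respectively. We call them \emph{switches}. In particular, elements of $L_i$ are not maximal.

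Let $\Lambda_i(x)$ and $\Lambda_i'(x)$ count the $G(\cO_\p)$-translates of $L_i$ and $L_i'$ containing $x$. Each of $L_1,L_1'$ has $(q+1)(q^2+q+1)$ translates, each of $L_2,L_2'$ has $q^2+q+1$, and $L_3$ has $q+1$. Hence
\begin{equation}\label{eq:switch}
\la\Lambda_1\ra_\sigma=q^{-2\sigma}\la\Lambda_1'\ra_\sigma,\qquad
\la\Lambda_2\ra_\sigma=q^{-4\sigma}\la\Lambda_2'\ra_\sigma,\qquad
\la\Lambda_3\ra_\sigma=(q+1)q^{-6\sigma}\la\one\ra_\sigma .
\end{equation}

\begin{lemma}\label{lem:types}
The non-maximal $x$ with $\Lambda_1(x)=\Lambda_2(x)=\Lambda_3(x)=0$ contribute $O(q^{-4\sigma})$ to $\la\one\ra_\sigma$, for $\sigma\ge1/2$.
\end{lemma}

\begin{proof}
As $\Lambda_2(x)=\Lambda_3(x)=0$, the forms $A$ and $B$ have no common factor modulo $\p$. So $R_x$ is the ring of the base scheme, which fails to be regular at some closed point $z$. The special fibre is non-reduced at $z$, so $z$ has degree $1$ or $2$.

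If $z$ has degree $1$, then $A$ and $B$ are linearly dependent in the cotangent space of $\PP^2_{\cO_\p}$ at $z$. This says that $\Lambda_1(x)\ne0$. So $z$ has degree $2$. By Hensel's lemma $R_x$ contains the integers of the unramified quadratic extension $F$ of $k_\p$. Thus $R_x=\cO_F+\p^j\cO_K$ with $j\ge1$, which has index $q^{2j}$ and a unique resolvent. There are $O(1)$ embeddings of $F$ in $K$.
\end{proof}

\begin{lemma}\label{lem:orders}
Fix $\sigma_0>1/2$. If $q$ is large in terms of $\sigma_0$, then $\la\one_{\nm}\ra_\sigma\ll q^{-2\sigma}$ for all $K$ and all $\sigma\ge\sigma_0$.
\end{lemma}

\begin{pro&#8203;of}
The function $\Lambda_1'(x)$ counts the lines contained in members of the pencil of $x$ modulo $\p$, and $\Lambda_2'(x)$ counts its base points. If $x$ is maximal, then its base scheme is finite modulo $\p$, and its resolvent is nonzero modulo $\p$ because $\p^4\nmid\Delta(x)$. Both counts are then $O(1)$. In general both are $O(q)$ unless a member of the pencil vanishes modulo $\p$. Hence
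\begin{equation}\label{eq:mult}
\Lambda_1'+\Lambda_2'\ll\one+q\one_{\nm}+q^2\Lambda_3 .
\end{equation}

Put $n=\la\one_{\nm}\ra_\sigma$, so that $\la\one\ra_\sigma=1+n$. Since $q^{3-6\sigma}\le1$, we get $\la\Lambda_1'+\Lambda_2'\ra_\sigma\ll1+qn$. Now \eqref{eq:switch} and Lemma \ref{lem:types} give
\[
n\ll q^{-2\sigma}(1+qn).
\]
Switches lower the index, so this inequality also holds for the finite sums obtained by bounding the index. For large $q$ the term $q^{1-2\sigma}n$ can be absorbed in the left side. Letting the bound on the index grow completes the proof.
\end{proof}

Define $\mathcal R:=\Lambda_1-\one_{\nm}$, so that $\one_{\max}=\one-\Lambda_1+\mathcal R$.

\begin{lemma}\label{lem:local}
With $\delta=\delta_\p(K)$, we have
\[
\la\Lambda_1\ra_1\ll q^{-2},\qquad\la\wh\Lambda_1\ra_1\ll q^3\delta,\qquad\la\mathcal R\ra_1\ll q^{-4}\delta,\qquad\la\wh{\mathcal R}\ra_1\ll q^{21/2}\delta .
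\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:switch}, \eqref{eq:mult} and Lemma \ref{lem:orders}.

For the second, note that $L_1$ has volume $q^{-5}$. The substitution $x_1\mapsto\pi x_1$ carries its dual lattice onto $L''=\{b_{11},b_{12},b_{13}\in\p\}$ and multiplies volumes by $q^{-8}$. Hence $\la\wh\Lambda_1\ra_1=q^3\la\Lambda''\ra_1$, where $\Lambda''(x)$ counts the singular points of the members of the pencil modulo $\p$. For unramified $K$, \eqref{eq:vol} gives $\la\Lambda''\ra_1\ll\int\Lambda''\ll1$. For all $K$, the inequality $\Lambda''\ll q\one+q^2\one_{\nm}+q^2\Lambda_3$ gives $\la\Lambda''\ra_1\ll q$.

Next we show that
\begin{equation}\label{eq:L2}
\|\mathcal R\|_1\le\|\mathcal R\|_2^2\ll q^{-4}.
\end{equation}
The translates of $L_1$ are indexed by a point of the plane and a member of the pencil. Two distinct translates differ in both, in the point only, or in the member only. There are $O(q^6)$, $O(q^5)$ and $O(q^4)$ such pairs, and their intersections have volume $q^{-10}$, $q^{-9}$ and $q^{-8}$. So $\int\Lambda_1(\Lambda_1-1)\ll q^{-4}$. By \eqref{eq:vol} and the mass formula of \cite{Bh3},
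\[
\int\one_{\max}=(1-q^{-1})(1-q^{-2})^2(1-q^{-3})(1+q^{-1}+2q^{-2}+q^{-3})=1-q^{-2}-2q^{-3}+O(q^{-4}).
\]
Also $\int\Lambda_1=q^{-2}+2q^{-3}+O(q^{-4})$. Thus $\int\mathcal R\ll q^{-4}$, and so the set where $\mathcal R=-1$ has volume $O(q^{-4})$. Elsewhere $\mathcal R^2\le\Lambda_1(\Lambda_1-1)$. This proves \eqref{eq:L2}.

The fourth bound follows from \eqref{eq:L2} and \eqref{eq:cauchy}, since $e\le3$. For unramified $K$, the third follows from \eqref{eq:L2} and \eqref{eq:vol}.

It remains to prove the third bound for ramified $K$. If $g$ is the switch attached to a translate $L$ of $L_1$, then $L=V(\cO_\p)\cap g^{-1}V(\cO_\p)$. Only one coset $G(\cO_\p)g$ makes $gx$ maximal. So at most one translate containing $x$ switches $x$ to a maximal element. By \eqref{eq:mult}, the positive part of $\mathcal R$ therefore contributes at most $q^{-2}\la\Lambda_1'\one_{\nm}\ra_1\ll q^{-3}$. The negative part contributes $O(q^{-4})$, by \eqref{eq:switch} and Lemma \ref{lem:types}.
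\end{proof}

\subsection{The sieve to maximal orders}

Fix $\eta=10^{-3}$. From now on $S$ is a finite set of primes containing those that divide $6d_k$, those at which $\Sigma$ imposes a condition, and those too small for \S3.1 with $\sigma_0=1/2+\eta^2$. For a finite set $\cS\supset S$, let $f^\cS_\p$ be the characteristic function of the maximal elements with algebra in $\Sigma_\p$ if $\p\in\cS$, and let $f^\cS_\p=\one$ otherwise. By \eqref{eq:unfold}, $Z(f^\cS,s)=c_kD_\cS(s)$, where
\[
D_\cS(s):=\wt\psi(s)\sum_K\frac{W_\cS(K,s)}{\#\Aut(K)},\qquad W_\cS(K,s):=\frac{\omega(\St(K))}{N\Delta(K)^s}\prod_{\p\notin\cS}\bigl(1+u_\p(K,s)\bigr).
\]
Here $K$ runs over the \'etale quartic algebras allowed by $\Sigma$, and $u_\p=[\one]-1\ll q^{-2\Re(s)}$. Let $D(s)$ be the same series without the product over $\p$.

Say that a family $(E_\cS)_\cS$ of functions \emph{converges well} to $E$ if the following holds. All of them extend meromorphically to $\Re(s)>4/5$, with poles only at $1$ and $5/6$. On each closed substrip of $4/5<\Re(s)\le2$, outside fixed discs around these two points, they are $O(|s|^{-2})$ and $E_\cS\to E$ uniformly as $\cS$ exhausts the primes.

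\begin{proposition}\label{prop:all}
The functions $D_\cS$ converge well to $D$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:sieve} to $-\Lambda_1$ and $\mathcal R$, with $(\alpha,\beta)=(2,3)$ and $(4,21/2)$. The two conditions are $\sigma>4/5$ and $\sigma>23/29$. The sum of $Z(f_\m,s)$ over all $\m$ is $c_kD(s)$, and the sum over $\m$ supported in $\cS$ is $c_kD_\cS(s)$. The zeros of $b(s-2)$ in $(4/5,1]$ are $5/6$ and $1$.
\end{proof}

\section{Counting non-generic algebras}

Let $D_\cS^\gen$ and $D^\gen$ be the parts of $D_\cS$ and $D$ coming from primitive fields. Such fields have no nontrivial automorphisms.

\begin{theorem}\label{thm:gen}
The functions $D_\cS^\gen$ converge well to $D^\gen$. Moreover $D_\cS-D_\cS^\gen$ has at most a simple pole at $5/6$.
\end{theorem}

Let $a(K)$ and $c(K)$ be the numbers of factors $k$ in $K$ and in its cubic resolvent. If $c(K)\ne3$, then
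\[
\one_{K\text{ primitive}}=1-a(K)-c(K)+2\cdot\one_{K\cong k^2\times F\text{ for some }F}.
\]
There are $O(X^{1/2+\epsilon})$ algebras with $c(K)=3$ and $N\Delta(K)\le X$, so their series converges absolutely for $\Re(s)>4/5$. By Proposition \ref{prop:all}, it suffices to treat the last three terms. We do so in the next two subsections.

\subsection{Algebras with a factor $k$}

We have
\[
\sum_K\frac{a(K)W_\cS(K,s)}{\#\Aut(K)}=\sum_{K_3}\frac{W_\cS(k\times K_3,s)}{\#\Aut(K_3)},
\]
with $K_3$ running over \'etale cubic algebras. We work with binary cubic forms $x$, writing $K_x$ for the algebra of $x$. Let $s_0$ be a parameter with $\Re(s_0)\ge\sigma_1>4/5$. For $\p\notin S$, write
\[
\one_{\max}(x)\bigl(1+u_\p(k_\p\times K_x,s_0)\bigr)=\one-\one_{\nm}+\phi'+\phi'',
\]
where $\phi'$ is supported on $\p\nmid\Delta(x)$, and $\phi''$ on the maximal $x$ with $\p\mid\Delta(x)$. These functions have periods $\p$ and $\p^2$. We have
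\[
\|\one_{\nm}\|_2\ll q^{-1},\qquad\|\phi'\|_2\ll q^{-2\sigma_1},\qquad\|\phi''\|_2\ll q^{-1/2-2\sigma_1}.
\]

Since $e\le2$ for cubic algebras, \eqref{eq:cauchy} shows that Proposition \ref{prop:sieve} applies to $-\one_{\nm}$, $\phi'$, $\phi''$, uniformly in $s_0$, with
\[
(\alpha,\beta)=(2,3),\qquad(2\sigma_1,\,2-2\sigma_1),\qquad(1+2\sigma_1,\,\tfrac72-2\sigma_1).
\]
In each case $\alpha\sigma-\beta(1-\sigma)>1$ on $[\sigma_1,1]$.

Now put $s_0=s$. Up to the factor $c_k\wt\psi(s)$, our series is the sum of those $Z(f_\m,s)$ in which $\phi'$ and $\phi''$ occur only outside $\cS$. This proves good convergence. The pole at $5/6$ is at most simple, because the cubic $b(s-2)$ has a simple zero there.

\subsection{Algebras with reducible resolvent}

We have
\[
\sum_K\frac{c(K)W_\cS(K,s)}{\#\Aut(K)}=\sum_F\frac1{\#\Aut(F)}\sum_{K/F}\frac{W_\cS(K,s)}{\#\Aut(K/F)},
\]
where $F/k$ and $K/F$ are \'etale quadratic algebras. Here $N\Delta(K)=N\Delta(F)^2N\Delta(K/F)$ and $\St(K)=\St(F)^2N_{F/k}\St(K/F)$.

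Expand the product in $W_\cS$ as a sum over squarefree $\n$ prime to $\cS$. Then fix the completions of $K/F$ at the set $S'$ of places above $\n$, $S$ and $\infty$. This can be done in $O(N\n^\epsilon)$ ways. The remaining sum over $K/F$ is the zeta function of the action $x\mapsto t^2x$ of $\GL_1$ over $F$. As in \cite{KW}, it is a combination of the functions
\[
\prod_{w\notin S'}\bigl(1+\xi(w)Nw^{-s}\bigr)=\frac{L^{S'}(s,\xi)}{L^{S'}(2s,\xi^2)},
\]
with entire coefficients of size $O(N\n^\epsilon)$ on $\Re(s)\ge0$. Here $\xi$ runs over the idele class characters of $F$ that are unramified outside $S'$ and satisfy $\xi^2=\omega\circ N_{F/k}$.

By genus theory there are $O((N\n\,N\Delta(F))^\epsilon)$ such $\xi$. They are tame above $\n$, so their conductors have norm $O(N\n^2)$. By the convexity bound, the term indexed by $(F,\n)$ is, away from $s=1$,
\[
\ll|s|^{O(1)}N\Delta(F)^{-2\sigma+(1-\sigma)/2+O(\epsilon)}N\n^{-2\sigma+(1-\sigma)+O(\epsilon)}\qquad(4/5\le\sigma=\Re(s)\le1+\epsilon).
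\]
This is summable over $F$ and $\n$. As $\wt\psi$ decays rapidly, we obtain good convergence, with no pole at $5/6$. The algebras $k^2\times F$ are treated in the same way, with $F/k$ in place of $K/F$. This proves Theorem \ref{thm:gen}. \qed

\section{Counting generic elements}

Fix $\cS$ and put $f=f^\cS$. We may assume $f\ge0$. Identify $\lambda>0$ with the idele of norm $\lambda$ having equal positive components at the infinite places and trivial components elsewhere. Let $G^1$ be the kernel of $|\chi|$ on $G(\A)$, and put
\[
I(\lambda):=\int_{G^1/G(k)}\omega(\chi(g))\sum_{x\in V(k)\text{ generic}}f(\lambda^{-1}gx)\,dg .
\]
This vanishes for small $\lambda$, and
\begin{equation}\label{eq:mellin}
c_kD_\cS^\gen(s)=6\int_0^\infty\lambda^{-12s}I(\lambda)\,d^\times\lambda .
\end{equation}
Put $R(f)=0$ if $\omega^3\ne1$, and otherwise put
\begin{equation}\label{eq:R}
R(f):=\frac16\,d_k^{-13/2}\sum_\pm\prod_v\int_{V(k_v)}f_v(x)M_v^\pm(x)\,dx .
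\end{equation}
The infinite places form a single factor, and the products are defined by analytic continuation as in \S5.4.

\begin{theorem}\label{thm:count}
There are constants $c_1,c_2,c_3$ such that, as $\lambda\to\infty$,
\[
I(\lambda)=\one_{\omega=1}\wh f(0)\lambda^{12}+c_1\lambda^{11.2}+c_2\lambda^{10.5}+c_3\lambda^{10.3}+2R(f)\lambda^{10}+O(\lambda^{10-\eta/4}).
\]
\end{theorem}

A quantity is \emph{negligible} if it is $O(\lambda^{10-\eta/4})$. We omit the factor $\omega(\chi(g))$ from the notation until \S5.4.

\subsection{Setup}

Let $P\subset G$ be the stabilizer of the subspace $A=0$, and let $Q$ be the stabilizer of $V_0=\{a_{11}=b_{11}=0\}$. Write $g\in G^1$ as $\kappa h$, with $\kappa$ in the standard maximal compact subgroup and $h$ in the triangular Borel subgroup of $P\cap Q$. Define $t,t_1,t_2,t_3>0$, with $t_1t_2t_3=1$, by requiring that the diagonal part of $\lambda^{-1}h$ multiply each coordinate $\alpha$ by an idele of norm $1/w(\alpha)$, where
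\[
w(a_{ij})=\lambda t_it_j/t,\qquad w(b_{ij})=\lambda t\,t_it_j .
\]
The rational points of $\PP^2$ correspond to cosets $\gamma Q(k)$. Such a point is a base point of $x$ when $\gamma^{-1}x\in V_0$, and we call $t_1(g\gamma)$ its \emph{height}.

We use three standard facts.

\begin{itemize}
\item[(a)] \emph{Reduction theory.} Haar measure is a constant times $t^{-2}(t_1/t_3)^2d^\times t\,d^\times t_1d^\times t_2$, times measures on compact spaces. There is a fundamental domain $\mathcal F$ for $G^1/G(k)$ on which $t\gg1$ and $t_1\ll t_2\ll t_3$. For $g\in\mathcal F$, both $t$ and $t_3$ are maximal on $gG(k)$ up to constants. Also $t(g\gamma)\ll1$ for $\gamma\notin P(k)$, and $t_1(g\gamma)\gg t_2$ for $\gamma\notin Q(k)$. The quotient $G^1/Q(k)$ is covered by the set where $t\gg1$ and $t_2\ll t_3$. We may identify $\mathcal F$ with $G^1/P(k)$ where $t$ is large, and with $G^1/Q(k)$ where $t_2/t_1$ is large.
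\item[(b)] \emph{Counting.} Suppose that some coordinates of $x$ are set to $0$. The number of $x\in V(k)$ with $f(\lambda^{-1}gx)\neq0$ is then $\ll\prod\max(1,w(\alpha))$, over the remaining coordinates. For $g\in\mathcal F$, a coordinate of such an $x$ vanishes unless $w(\alpha)\gg1$.
\item[(c)] \emph{Poisson summation.} Consider a coordinate subspace, stable under the Borel subgroup, all of whose coordinates have $w\gg\lambda^\eta$. A sum over a translate of it may be replaced by the adelic integral, with an error smaller than every power of $\lambda$.
\end{itemize}

The \emph{density} of an integrand is its size multiplied by $t^{-2}(t_1/t_3)^2$. In each estimate below, the variables are confined between fixed powers of $\lambda$, or the density decays geometrically outside such a range. So an integral is bounded by the largest density, up to powers of $\log\lambda$.

Put $T=\lambda^{2/5}$. Following \cite{ST1}, we write $I=I^{(1)}+I^{(2)}$, the parts with $t\le T$ and $t>T$.

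\begin{lemma}\label{lem:discard}
The pairs $(g,x)$ of each of the following kinds contribute negligibly to $\int_{G^1/G(k)}\sum_xf(\lambda^{-1}gx)\,dg$:
\begin{itemize}
\item[\rm(i)] those for which some $\gamma\in G(k)$ has $t(g\gamma)\ll T$, with $\gamma^{-1}x$ having $\disc(A)=0$;
\item[\rm(ii)] those for which $x$ has a rational base point of height greater than $\lambda^{\eta/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:unfold}, an algebra $K$ contributes at most a constant times the number of its orders with resolvent that are maximal at $\cS$ and have $N\Delta\ll\lambda^{12}$. By Lemma \ref{lem:orders}, this is
\begin{equation}\label{eq:oneK}
\ll(\lambda^{12}/N\Delta(K))^{1/2+\eta^2}\le\lambda^{6+12\eta^2}N\Delta(K)^{-1/2}.
\end{equation}
Replace $(g,x)$ by $(g\gamma,\gamma^{-1}x)$ for the relevant $\gamma$, and write $g=\kappa h$. Then $\lambda^{-1}hx$ is integral at the finite places and bounded at infinity.

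In case (i) the resolvent is $v$ times a binary quadratic form, whose discriminant $J$ is a semi-invariant of the Borel subgroup. The product formula gives $|J(\lambda^{-1}hx)|_\A=(\lambda^6t^2)^{-1}$. So $J(hx)$ generates an ideal of norm $O(\lambda^6T^2)$. This ideal is divisible by the squarefree part of $\Delta(K)$. By genus theory, $O(\lambda^\epsilon)$ algebras with reducible resolvent share a given discriminant. Hence the sum of $N\Delta(K)^{-1/2}$ is $O(\lambda^{3+\epsilon}T)$, and \eqref{eq:oneK} sums to $O(\lambda^{9.5})$.

In case (ii), write $A=x_1\ell+A'$ and $B=x_1\ell'+B'$, with $\ell,\ell',A',B'$ forms in $x_2,x_3$. Projection from the base point shows that $K=k\times K_3$, where $K_3$ is the algebra of the binary cubic form $\ell B'-\ell'A'$. Its discriminant $J$ satisfies $|J(\lambda^{-1}hx)|_\A=\lambda^{-8}t_1^2$. Thus $N\Delta(K)\ll\lambda^{8-\eta}$, and \eqref{eq:oneK} sums to $O(\lambda^{10-\eta/2+12\eta^2+\epsilon})$.
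\end{proof}

For $g\in\mathcal F$, case (i) covers every $x$ with reducible resolvent when $t\le T$. When $t>T$, it covers every such $x$ with $\disc(A)\ne0$.

\subsection{The part with $t$ small}

\begin{proposition}\label{prop:small}
Up to a negligible error, $I^{(1)}-\one_{\omega=1}\wh f(0)\lambda^{12}$ is a fixed linear combination of $\lambda^{12}T^{-2}$, $\lambda^{21/2}$ and $\lambda^{21/2}T^{-1/2}$.
\end{proposition}

\begin{proof}
Put $\tau=\lambda^{-1/2}$. An element with irreducible resolvent has $\disc(A)\neq0$ and at most one rational base point. By Lemma \ref{lem:discard}(ii), $I^{(1)}=I'-I''$ up to a negligible error. Here $I'$ counts the elements with irreducible resolvent and no base point of height less than $\tau$, and $I''$ counts those among them that have a base point of height in $[\tau,\lambda^{\eta/2}]$.

\medskip\noindent\textbf{Step 1: the deep region.}
Call $g\in\mathcal F$ \emph{deep} if $w(a_{12})\ll\lambda^\eta$, that is, if $t_3\gg\lambda^{1-\eta}/t$. An element counted by $I'$ can occur only if $w(a_{13}),w(a_{22})\gg1$, since $\disc(A)\ne0$. It also requires $w(b_{11})\gg1$, since either $x\notin V_0$ or $t_1\ge\tau$. So every coordinate other than $a_{11},a_{12}$ has $w\gg1$. On the deep region the density of $I'$ is therefore
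\[
\ll\frac{\lambda^{12+2\eta}}{w(a_{11})w(a_{12})}\cdot\frac{t_1^2}{t^2t_3^2}=\frac{\lambda^{10+2\eta}}{t_3}\ll\lambda^{9+3\eta}T,
\]
which is negligible.

\medskip\noindent\textbf{Step 2: evaluation of $I'$.}
Outside the deep region $t_2\gg\lambda^{(\eta-1)/2}$, so only the point $[1:0:0]$ can have height less than $\tau$. By Lemma \ref{lem:discard}(i) we may drop the condition on the resolvent. By (c), the integrand then becomes
\[
\Phi(g):=\sum_{(a_{11},b_{11})\in k^2}\int_{V_0(\A)}f\bigl(\lambda^{-1}g(a_{11},b_{11},y)\bigr)\,dy,
\]
with the term $(0,0)$ omitted when $t_1<\tau$.

Put $u=\lambda t_1^2$, so that $w(a_{11})=u/t$ and $w(b_{11})=ut$. Then $\Phi$ vanishes unless $ut\gg1$, and $\Phi\ll\lambda^{12}(1+t/u)$. On the deep region its density is $\ll\lambda^{11+\eta}t^{-1}t_3^{-2}\ll\lambda^{9+3\eta}T$. So we may integrate $\Phi$ over all of $\mathcal F\cap\{t\le T\}$.

Write $\Phi=\lambda^{12}(\wh f(0)+\varphi)$. The constant term contributes $\lambda^{12}\wh f(0)(\one_{\omega=1}-cT^{-2})$ for some $c$. By Poisson summation, $\varphi$ decays rapidly as $u/t\to\infty$, so we may impose or remove the condition $u\le\lambda^\eta t$. Under this condition $\mathcal F$ and $G^1/Q(k)$ differ only where $t_2\ll t_1$. There the density of $\lambda^{12}\varphi$ is $\ll\lambda^{12}(1+t/u)t^{-2}t_1^6\ll\lambda^{9+3\eta}T$. Hence we may integrate $\varphi$ over the part $t\le T$ of $G^1/Q(k)$.

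Now $\varphi$ depends on $\lambda,t_1,t_2,t_3$ only through $u$. After integration over $t_2$, the measure is a constant times $t^{-2}t_1^3\,d^\times t\,d^\times t_1$, and $t_1^3=\lambda^{-3/2}u^{3/2}$. So the integral of $\lambda^{12}\varphi$ is $\lambda^{21/2}J(T)$, where the function $J$ does not depend on $\lambda$.

To evaluate $J(T)$, let $t$ be large. By Poisson summation, $\varphi$ is a sum of values of $\wh f$ over the nonzero $(y_1,y_2)\in k^2$ dual to $(a_{11},b_{11})$, minus a term $O(u^{-2})$ when $u<1$. Let $\varphi_1$ be the part with $y_2=0$. It depends on $u$ and $t$ only through $u/t$, so $\int\varphi_1u^{3/2}d^\times u$ is a multiple of $t^{3/2}$. Moreover
\[
\varphi-\varphi_1\ll\begin{cases}t/u&\text{if }ut\le1,\\(1+t/u)(ut)^{-10}+u^{-2}&\text{if }ut>1,\end{cases}
\]
so $\int(\varphi-\varphi_1)u^{3/2}d^\times u\ll t^{1/2}$. Integrating against $t^{-2}d^\times t$ gives
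\[
J(T)=c'+c''T^{-1/2}+O(T^{-3/2}).
\]
The error contributes $\lambda^{21/2}T^{-3/2}=\lambda^{9.9}$.

\medskip\noindent\textbf{Step 3: evaluation of $I''$.}
Unfolding writes $I''$ as an integral over the part of $G^1/Q(k)$ with $t\le T$ and $\tau\le t_1\le\lambda^{\eta/2}$. The integrand is the sum over the $x\in V_0(k)$ with irreducible resolvent. We claim that it may be replaced by the integral over $V_0(\A)$. That integral is $\lambda^{10}t_1^{-4}$ times a bounded function independent of $\lambda$ and of $t,t_1,t_2,t_3$. Its density is $O(\lambda^{10}t^{-2}t_2^2)$.

If $w(a_{12})$ and $w(a_{22})$ both exceed $\lambda^\eta$, the claim follows from Lemma \ref{lem:discard}(i) and (c). Otherwise $t_2^2\ll\lambda^{2\eta-1}t^2$, and the integral over $V_0(\A)$ has density $O(\lambda^{9+2\eta})$. It remains to bound the sum in this case. If $w(a_{12})\le\lambda^\eta$, then $g$ lies above the deep region, and Step 1 applies. If $w(a_{22})\le\lambda^\eta<w(a_{12})$, then only $a_{22}$ and $b_{22}$ can have small $w$. By (b), the density is
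\begin{equation}\label{eq:pointdensity}
\ll\lambda^{10}t^{-2}t_2^2+\lambda^9t^{-1}+\lambda^{10}t^{-4}t_1^2\,w(a_{12})^{-2}.
\end{equation}
This is $O(\lambda^{10-\eta})$, and the claim follows.

Up to a negligible error we therefore have, for some constant $c$,
\[
I''=\lambda^{10}\bigl(c+O(T^{-2})\bigr)\int_\tau^{\lambda^{\eta/2}}t_1^{-1}\,d^\times t_1=c\lambda^{21/2}+O(\lambda^{10-\eta/2}).\qedhere
\]
\end{proof}

\subsection{The part with $t$ large}

\begin{proposition}\label{prop:large}
Up to a negligible error, $I^{(2)}$ equals
\[
I_P:=\int_{G^1/P(k),\ t>T}\ \sum_{\disc(A)\ne0}\int f(\lambda^{-1}g(A,B))\,dB\,dg .
\]
\end{proposition}

\begin{proof}
Let $g\in\mathcal F$. Both integrands vanish unless $w(a_{13}),w(a_{22})\gg1$, and this forces $t\ll\lambda$.

First suppose that $w(b_{11})<\lambda^\eta$. Then $a_{11}=0$. The volume of the admissible $B$ is $O(\lambda^6t^6)$. So is their number when $x$ is generic, because then $w(b_{11})\gg1$. Hence both integrands have density
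\[
\ll\frac{\lambda^{12}}{w(a_{11})}\Bigl(1+\frac1{w(a_{12})}\Bigr)\frac{t_1^2}{t^2t_3^2}=\frac{\lambda^{11}}{t\,t_3^2}+\frac{\lambda^{10}}{t_3}.
\]
Since $t_3^2\gg1/t_1>(\lambda^{1-\eta}t)^{1/2}$, this is $\ll\lambda^{21/2+\eta}T^{-3/2}+\lambda^{9.8}$, which is negligible.

Now suppose that $w(b_{11})\ge\lambda^\eta$. By (c), the integrand of $I_P$ may be replaced by the sum over all $x$ with $\disc(A)\ne0$. By Lemma \ref{lem:discard}, it remains to bound the contribution of the $x$ with a base point of height at most $\lambda^{\eta/2}$. Unfold this to $G^1/Q(k)$. In the new coordinates $x\in V_0$ and
\[
(\lambda t)^{-1/2}\ll t_1\le\lambda^{\eta/2},\qquad t_2^2\ll1/t_1,\qquad w(a_{23}),\,w(a_{33})\gg\lambda^{-\eta/2}.
\]

If $a_{12}\ne0$, then $w(a_{12})\gg1$. The density is then at most $\lambda^\eta$ times \eqref{eq:pointdensity}, and so is $O(\lambda^{21/2+\eta}T^{-3/2})$.

If $a_{12}=0$, then $a_{13}a_{22}\ne0$ because $\disc(A)\ne0$, and $b_{12}\ne0$ because $\Delta(x)\ne0$. These three coordinates are semi-invariants on $V_0\cap\{a_{12}=0\}$, so each has $w\gg1$. In particular $t_2\ll\lambda/t$. By (b), the density is
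\[
\ll\lambda^{9+\eta}t^{-1}t_2/t_1\ll\lambda^{21/2+\eta}T^{-3/2}.\qedhere
\]
\end{proof}

\subsection{The zeta function of ternary quadratic forms}

The Levi subgroup of $P$ consists of the elements $(\mathrm{diag}(u,u'),g_3)$ with $uu'\chi=1$. We identify it with $\GL_1\times\GL_3$ by means of $(u,g_3)$. It acts on $A$ through its quotient $G_3$ by the torus $\{(z^{-2},z)\}$, and multiplies $\disc(A)$ by $\nu=u^3\chi^2$. The map $(u,g_3)\mapsto g_3/(u\chi)$ identifies $G_3$ with $\GL_3$, and $\nu$ with $\det^{-1}$.

Comparing the Tamagawa measures of $G$ and $P$ gives $dg=c_P|u'/u|\,d\kappa\,dl\,dn$. Here $d\kappa$ is the probability measure, $dl$ and $dn$ are the Tamagawa measures of the Levi subgroup and the unipotent radical, and
\[
c_P=r_kd_k^{-1/2}\prod_{v\mid\infty}\mathrm{vol}\,\PP^1(k_v)\prod_\p(1-1/q)\,\mathrm{vol}\,\PP^1(k_\p).
\]
The measure on $\PP^1(k_v)$ is the one which is invariant under the maximal compact subgroup and agrees with $dt$ at $t=0$.

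Put $f_1(A)=\iint f(\kappa(A,B))\,dB\,d\kappa$, and absorb $\lambda^{-1}$ into the Levi element. Then $|\chi|=\lambda^{-6}$ and $|\nu|=(t/\lambda)^3$. The integral over $B$ produces the factor $|u'|^{-6}|\chi|^{-4}$, and
\[
|u'/u|\cdot|u'|^{-6}|\chi|^{-4}=|\nu|^{4/3}|\chi|^{-5/3}.
\]
The element $(z^{-2},z)$ multiplies $\chi$ by $z^3$. Integrating over $z$ shows that $I_P=0$ unless $\omega^3=1$. In that case $\omega(\chi)=\omega^2(\nu)$, and
\begin{equation}\label{eq:IP}
I_P=\frac{c_P}3\,\lambda^{10}\int_{G_3(\A)/G_3(k),\ |\nu|>(T/\lambda)^3}\omega^2(\nu)|\nu|^{4/3}\sum_{\disc(A)\ne0}f_1(hA)\,dh .
\end{equation}

Let $Z_3(w)$ be this integral over all of $G_3(\A)/G_3(k)$, with $w$ in place of $4/3$. The $G_3(k)$-orbits of nondegenerate forms correspond to conics over $k$. These are classified by the set of places where they are anisotropic, which can be any finite set of non-complex places of even size. Each stabilizer is a special orthogonal group, of Tamagawa number $2$ \cite{We}. Hence, for $\Re(w)>2$,
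\[
Z_3(w)=r_k^{-1}d_k^{-3}\sum_\pm Z_\infty^\pm(w)\prod_\p\frac{Z_\p^\pm(w)}{1-1/q},
\]
where
\[
Z_v^\pm(w):=\int f_{1,v}(A)\,\varepsilon^\pm(A)\,\omega_v^2(\disc A)\,|\disc A|_v^{w-2}\,dA .
\]
This splitting into two Euler products is that of Ibukiyama--Saito \cite{IS}. For $\p\notin\cS$ the local integrals are the classical ones, computed by sorting $A$ by its rank modulo $\p$:
\begin{equation}\label{eq:igusa}
\frac{Z_\p^\pm(w)}{(1-q^{-1})(1-q^{-3})}=\begin{cases}L_\p(w-1,\omega^2)\,L_\p(2w-1,\omega)&\text{for }+,\\L_\p(w,\omega^2)\,L_\p(2w-2,\omega)&\text{for }-.\end{cases}
\end{equation}
The other factors are holomorphic for $\Re(w)>1$, and $Z^\pm_\infty$ decays rapidly in vertical strips. So $Z_3$ continues to $\Re(w)>1$, with at most simple poles at $2$ and $3/2$. By Mellin inversion, the integral in \eqref{eq:IP} is
\[
Z_3(4/3)+c(\lambda/T)^2+c'(\lambda/T)^{1/2}+O\bigl((\lambda/T)^{-1+\epsilon}\bigr).
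\]

Finally, $|\disc(uA+vB)|_v^{-2/3}$ is homogeneous of degree $-2$ in $(u,v)$. So at $w=4/3$ the average over $\kappa_v$, multiplied by $\mathrm{vol}\,\PP^1(k_v)$, is the integral over the pencil in \eqref{eq:M}. The measure $dB$ contributes a further factor $d_k^{-3}$. Therefore $c_PZ_3(4/3)=6R(f)$, where the products in \eqref{eq:R} are continued by means of \eqref{eq:igusa}. With Propositions \ref{prop:small} and \ref{prop:large}, this proves Theorem \ref{thm:count}. \qed

\section{Putting it all together}

\noindent\textbf{Proof of Theorem \ref{thm:shintani}.}
By \eqref{eq:mellin} and Theorem \ref{thm:count}, $D_\cS^\gen$ has at most a simple pole at $5/6$. By Theorem \ref{thm:gen}, so does $D_\cS$. A general zeta integral \eqref{eq:unfold} is a finite combination of the functions $D_S$ for various $\Sigma$, with coefficients $c_k\prod_{\p\in S}[f_\p](K_\p,s)$. These coefficients are holomorphic for $\Re(s)>1/4$: the largest root of $b$ is $-3/4$, so $|\Delta|_\p^{s-1}$ is locally integrable there. Now choose $\psi$ with $\wt\psi(5/6)\ne0$. \qed

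\medskip

To pass from rings to fields we need one more local estimate.

\begin{lemma}\label{lem:conv}
If $\omega^3=1$ and $\p\notin S$, then $\int\one_{\nm}(x)|M_\p^\pm(x)|\,dx\ll q^{-4/3}$.
\end{lemma}

\begin{proof}
By invariance under $G(\cO_\p)$, the integral is $\ll\int|\disc A|_\p^{-2/3}\mu(A)\,dA$, where $\mu(A)$ is the volume of the $B$ for which $(A,B)$ is not maximal. We sort $A$ by its rank modulo $\p$.

The forms of rank $3$ lie in one $P(\cO_\p)$-orbit, so on them $\mu\ll\int\one_{\nm}\ll q^{-2}$. For forms of rank $2$, the polynomial $B\mapsto\Delta(A,B)$ is nonzero modulo $\p$, so $\mu\ll q^{-1}$. On these forms $\disc$ is a local coordinate, so the integral of $|\disc A|_\p^{-2/3}$ over them is $O(q^{-1/3})$. The same computation shows that its integral over all forms of rank at least $2$ is $(1-q^{-1})(1-q^{-3})/(1-q^{-1/3})$. By \eqref{eq:igusa}, its integral over the remaining forms is $O(q^{-5/3})$.
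\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:main}.}
By \eqref{eq:mellin} and Theorem \ref{thm:count}, $D_\cS^\gen$ has at most simple poles at $1$ and $5/6$, with residues $\one_{\omega=1}\wh{f^\cS}(0)/(2c_k)$ and $R(f^\cS)/c_k$. By Theorem \ref{thm:gen}, the poles of $D^\gen$ are also at most simple, and their residues are the limits of these. By \eqref{eq:vol}, the first limit is $C_1(\Sigma,\omega)\wt\psi(1)$.

For the second, let $\omega^3=1$. At an infinite place $|\Delta(x)|_v^{1/6}M_v^\pm(x)$ is constant on orbits. So the archimedean factor in \eqref{eq:R} is $\wt\psi(5/6)\prod_{v\mid\infty}m_v^\pm$. By \eqref{eq:vol}, the factor at $\p\in\cS$ is $\gamma_\p m_\p^\pm$. By \eqref{eq:igusa}, the factor at $\p\notin\cS$ is
\[
L_\p(1/3,\omega^2)\bigl(1+O(q^{-4/3})\bigr)\quad\text{or}\quad L_\p(2/3,\omega)\bigl(1+O(q^{-4/3})\bigr),
\]
according to the sign. By Lemma \ref{lem:conv}, $m_\p^\pm$ satisfies the same estimate. So the products in Theorem \ref{thm:main} converge absolutely, and $R(f^\cS)/c_k\to C_{5/6}(\Sigma,\omega)\wt\psi(5/6)$.

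The asymptotic formula now follows on moving the contour in
\[
N_\Sigma(\psi,\omega,X)=\frac1{2\pi i}\int_{\Re(s)=2}D^\gen(s)X^s\,ds
\]
to $\Re(s)=4/5+\epsilon$.

It remains to check \eqref{eq:table}. For the cubic form $uv(u-v)$, of discriminant $1$, each of the three arcs of $\PP^1(\R)$ between its roots contributes $\int_0^1(t(1-t))^{-2/3}dt=\mathcal B$. For $u^3+v^3$, of discriminant $-27$, we have $\int_\R|1+t^3|^{-2/3}dt=\mathcal B$, and $27^{1/6}=\sqrt3$. If the pencil has a real base point, all its members are isotropic. If it has none, exactly one of the three arcs consists of definite forms. The last column is the complex beta integral. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{thm:steinitz}.}
The formula follows from Theorem \ref{thm:main} by orthogonality of characters.

Suppose that $L(1/3,\omega^2)\ne0$. At each prime of small norm, prescribe the product of $k_\p$ with the unramified cubic field. For this algebra $M_\p^\pm=1+1/q$. The first summand of $C_{5/6}(\Sigma,\omega)$ is then nonzero.

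At one further prime, prescribe either $k_\p^4$ or $F\times F$, where $F$ is the unramified quadratic field. Both have split resolvent, so they have the same value $M\ne0$ of $M_\p^+$. For $k_\p^4$ we also have $M_\p^-=M$. For $F\times F$, two members of the pencil reduce to pairs of conjugate lines, and a nearby member is anisotropic exactly when its discriminant has odd valuation. Hence
\[
M-M_\p^-(F\times F)=4\Bigl(1-\frac1q\Bigr)\sum_{j\ge1\text{ odd}}\bigl(\omega^2(\p)q^{-1/3}\bigr)^j\ne0 .
\]
So $C_{5/6}(\Sigma,\omega)$ cannot vanish for both choices. \qed

\end{document}
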